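# The Atiyah conjecture for free orthogonal, unitary and permutation quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the kernel of every matrix over the Hopf algebra of $O_N^+$ or $U_N^+$ ($N\ge2$) has integer von Neumann dimension. For $S_N^+$ ($N\ge5$) the dimension lies in $\frac1N\mathbb Z$. Consequently the first two Hopf algebras embed in skew fields of affiliated operators, and their non-scalar self-adjoint elements have no eigenvalues.

## 1. Introduction

Let $G$ be a compact quantum group whose Haar state $\tau$ is a trace. Write $A=\mathrm{Pol}(G)$, $M=L^\infty(G)$ and $\mathcal H=L^2(M,\tau)$. The algebra $\mathrm{Pol}(O_N^+)$ has self-adjoint generators $u_{ab}$, $1\le a,b\le N$, and relations $uu^t=u^tu=1$. For $\mathrm{Pol}(S_N^+)$ the relations say that each row and column of $u$ consists of orthogonal projections with sum $1$.

A matrix $T\in M_{m\times n}(A)$ acts from $\mathcal H^n$ to $\mathcal H^m$. Its kernel projection $p$ lies in $M_n(M)$, and
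$$\dim\ker T=\tau(p):=\sum_a\tau(p_{aa}).$$
For torsion-free group algebras, the strong Atiyah conjecture is the assertion that these numbers are integers. Equivalently, the algebra lies in a skew field inside the algebra $\mathcal U$ of operators affiliated with $M$. Kyed and Thom proposed the extension to torsion-free quantum groups [KT, end of §3].

**Previous results.**

* Kyed and Thom proved the conjecture when $G$ is coamenable and $A$ is a domain. This covers $O_2^+$, but no $O_N^+$ with $N\ge3$.
* The K-theory computations of Voigt and Vergnioux–Voigt [Vo1, Vo2, VeVo] determine the traces of projections over the reduced C\*-algebras of $O_N^+$, $S_N^+$ and $U_N^+$. They control $\dim\ker T$ when $0$ is isolated in the spectrum of $T^*T$.
* Particular matrices were treated in the computations of $L^2$-Betti numbers [V3, CHT, KR] and of the law of $u_{11}$ [BCZ].
* Integrality is known for free groups [L] and for free or sufficiently regular random variables [SS, MSY]. These results do not apply to $O_N^+$, whose generators satisfy relations and whose first $L^2$-Betti number vanishes.

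**Theorem A.** *Let $T$ be any matrix over $\mathrm{Pol}(G)$.*

1. *If $G=O_N^+$ or $U_N^+$ with $N\ge2$, then $\dim\ker T\in\mathbb Z$.*
2. *If $G=S_N^+$ with $N\ge5$, then $\dim\ker T\in\frac1N\mathbb Z$.*
3. *If $G$ is the quantum reflection group $\mathbb Z_t\wr_*S_N^+$ with $N\ge5$, then $\dim\ker T\in\frac1{tN}\mathbb Z$.*

The denominators are optimal, since the algebras in (2) and (3) contain projections of trace $1/N$ and $1/(tN)$. To our knowledge, all cases with $N\ge3$ are new even for $1\times1$ matrices.

**Corollary B.** *For $G=O_N^+$ or $U_N^+$ with $N\ge 2$, the rational closure of $A$ in $\mathcal U$ is a skew field. Every non-scalar self-adjoint element of $A$ has an atomless distribution.*

The main step concerns a Sobolev space of order $1/2$. For $G=O_N^+$ or $S_N^+$, let $x=\sum_kx_k$ be the Peter–Weyl decomposition recalled in §2, and put
$$\|x\|_{\mathcal A}^2=\sum_k(k+1)\|x_k\|_2^2,\qquad \mathcal A=\{x\in M:\|x\|_{\mathcal A}<\infty\}.$$

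**Theorem C.** *Let $G=O_N^+$ with $N\geq3$ and $\kappa=1$, or $G=S_N^+$ with $N\ge5$ and $\kappa=N$.*

1. *The kernel projection of every matrix over $A$ has entries in $\mathcal A$.*
2. *Every projection $p\in M_n(M)$ with entries in $\mathcal A$ satisfies $\kappa\tau(p)\in\mathbb Z$.*

**Method.** Härtel [H] determined kernels of module maps over $\mathrm{Pol}(O_N^+)$ by passing to leading terms and normal words. In this way he proved exactness of the Collins–Thom resolution
$$0\to A\to A^{N^2}\to A^{N^2}\to A\to\mathbb C\to0.$$
We carry this idea to Hilbert space, replacing the normal words of length $k$ by the $k$-th Peter–Weyl space. Up to scalars and transposition, the linear parts of his three differentials are the maps $\mu^*$, $R\otimes1$ and $\mu$ of §5. Their leading terms assemble into a partial isometry with a one-dimensional defect, coming from the empty word. We show that its commutators with $\mathcal A$ lie in the Schatten class $\mathcal S^3$, and that the resulting index equals the trace.

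Proving integrality through an index goes back to Connes [Co] and Linnell [L] for free groups. The decomposition used in §5 is, for $O_N^+$, that of Vergnioux's quantum Cayley tree [V1].

## 2. Preliminaries

In §§2–7 we treat two cases together:

* **Case O:** $G=O_N^+$, $N\ge3$, $s=1$, $\kappa=1$.
* **Case S:** $G=S_N^+$, $N\ge5$, $s=2$, $\kappa=N$.

Write $\delta=N^{1/s}=q+q^{-1}$ with $0<q<1$. Put $[k]=(q^{-k}-q^k)/(q^{-1}-q)$ and $d_k=[k+1]$. Then $d_k\asymp q^{-k}$ for $k\ge0$, and $\delta d_k=d_{k-1}+d_{k+1}$. The letter $C$ denotes constants depending only on $N$.

### Representations

Let $V=\mathbb C^N$ be the representation $u$, with basis $(e_a)$. By Banica [B1, B3], the intertwiners $V^{\otimes a}\to V^{\otimes b}$ are the Temperley–Lieb morphisms from $sa$ to $sb$ strands, with loop value $\delta$. Diagrams act by real matrices.

Write $1_k$ for the identity on $k$ strands, $\cup_j$ for $j$ nested cups, $\cup=\cup_1$, and $f_k$ for the Jones–Wenzl projection. In case S, the product of the algebra $\mathbb C^N$ is $\delta^{-1/2}1_1\otimes\cup^*\otimes1_1$, and its unit is $\delta^{1/2}\cup$.

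The irreducible representations are the ranges $H_k$ of $f_k$, for $k\in s\mathbb N$. They are self-conjugate and have dimension $d_k$. The product $H_m\otimes H_k$ is multiplicity free, and contains $H_l$ exactly when
$$m=h+j,\qquad k=j+i,\qquad l=h+i\qquad(h,i,j\in\mathbb N).\tag{1}$$
The isometric intertwiner $H_l\to H_m\otimes H_k$ is
$$v=\gamma\,(f_m\otimes f_k)(1_h\otimes t_j\otimes1_i)f_l,\qquad t_j=d_j^{-1/2}(f_j\otimes f_j)\cup_j .\tag{2}$$

We use two published estimates, valid in the Temperley–Lieb category for every $0<q<1$:
$$0<\gamma\le C,\qquad \|(f_{a+b}\otimes1_c)(1_a\otimes f_{b+c})-f_{a+b+c}\|\le Cq^b.\tag{3}$$
The second is [VV, Lemma A.4]. The first follows from $[n]!\asymp q^{-n(n-1)/2}(1-q^2)^{-n}$ and the theta-net formula ([KL]; see also [V2, Lemma 4.8])
$$\gamma^{-2}d_jd_l=\frac{[h+i+j+1]!\,[h]!\,[i]!\,[j]!}{[m]!\,[k]!\,[l]!}.$$

Since $\tau$ is a trace, the partial trace of an intertwiner over the last tensor factor is an intertwiner. Schur's lemma therefore gives
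$$(\mathrm{id}\otimes\mathrm{Tr})(vv^*)=(d_l/d_m)\,1.\tag{4}$$

### The action of $G\times G$

The formula $u_{ab}\mapsto\sum_{c,d} u_{cd}\otimes(u_{ca}\otimes u_{db})$ defines an action of $G\times G$ on the algebra $A$. "Equivariant" always refers to $G\times G$, and $\boxtimes$ denotes the outer tensor product of representations. Put $V_1=V\boxtimes\mathbb C$ and $V_2=\mathbb C\boxtimes V$.

Let $A_k=A_k^*$ be the span of the coefficients $u^k_{ab}$ of $H_k$ in a real orthonormal basis. Then $A=\bigoplus_k A_k$, and $x_k$ denotes the component of $x\in\mathcal H$ in $A_k$. The map $\sqrt{d_k}\,u^k_{ab}\mapsto e_a\otimes e_b$ identifies $A_k$ unitarily and equivariantly with $H_k\boxtimes H_k$. For $x\in A_m$ and $y\in A_k$,
$$(xy)_l=\sqrt{d_md_k/d_l}\;(v\boxtimes v)^*(x\otimes y).\tag{5}$$

## 3. Regularity of kernel projections

We prove Theorem C(1) by restricting to the dual of a virtually free group $\Gamma$.

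In case O let $\Gamma=\mathbb Z_2^{*N}$, with generators $g_a$, and put $\pi(u)=\mathrm{diag}(g_1,\dots,g_N)$. In case S let $\Gamma=\mathbb Z_2*\mathbb Z_{N-2}$. Take $\pi(u)$ block diagonal, with the two circulant blocks formed by the minimal projections of $\mathbb C\mathbb Z_2$ and $\mathbb C\mathbb Z_{N-2}$. In both cases $\pi:A\to\mathbb C\Gamma$ is a morphism of Hopf \*-algebras and $\Gamma$ is non-amenable. Let $|g|$ be the number of syllables in the reduced word of $g$.

The matrix $\pi(u^k)$ is unitarily equivalent to a diagonal matrix of group elements. Let $\nu_k(g)$ be the proportion of its diagonal entries equal to $g$.

**Lemma 1.** *There is $c>0$ such that $\sum_g|g|\nu_k(g)\ge ck$ for all large $k$.*

*Proof.* Let $\chi=\sum_a u_{aa}$. Then $\pi(\chi)/N$ is a symmetric probability measure whose support generates $\Gamma$. In case S it is also a positive operator. By Kesten's theorem, the self-adjoint operator $y=\pi(\chi)^{1/s}$ on $\ell^2\Gamma$ has norm less than $\delta$. Choose $q'\in(q,1)$ with $\|y\|\le q'+1/q'$.

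By the fusion rules, $d_k\sum_g\nu_k(g)g=U_k(y)$, where $U_0=1$, $U_1=t$ and $U_{k+1}=tU_k-U_{k-1}$. Hence
$$\|\nu_k\|_{\ell^2}\le U_k(q'+1/q')/d_k\le C(q/q')^k.$$
The ball of radius $2ck$ has at most $(N+1)^{2ck}$ elements. For small $c$, Cauchy–Schwarz shows that its $\nu_k$-measure tends to $0$. ∎

*Proof of Theorem C(1).* The homomorphism $\theta=(\mathrm{id}\otimes\pi\otimes\mathrm{id})(\Delta\otimes\mathrm{id})\Delta$ preserves traces. After reordering the factors, it extends to a normal embedding $M\to (M\bar\otimes M)\bar\otimes L\Gamma$. Write $\theta(x)=\sum_gx^g\otimes g$.

In a basis where $\pi(u^k)=\mathrm{diag}(g_c)$, we have $(u^k_{ab})^g=\sum_{c:\,g_c=g}u^k_{ac}\otimes u^k_{cb}$. The orthogonality relations give
$$\|x^g\|_2^2=\sum_k\nu_k(g)\|x_k\|_2^2\qquad(x\in M).\tag{6}$$

Let $p$ be the kernel projection of $T$. Replacing $T$ by $T^*T$, we may assume $T\in M_n(A)$. Work in the semifinite algebra $M_n(M\bar\otimes M)\bar\otimes B(\ell^2\Gamma)$.

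Fix a free factor of $\Gamma$, and let $S$ be the set of reduced words ending in that factor. Let $F$ act as $1$ on $\ell^2S$ and as $-1$ on its orthogonal complement. If $|h|>|g|$, then $h$ and $gh$ have the same last syllable. Thus $\theta(T)$ and $F\theta(T)F$ agree on the range of $1-z$, where $z$ is the projection associated with a large ball in $\Gamma$. Note that $z$ has finite trace.

The kernel projections $\theta(p)$ and $F\theta(p)F$ therefore have the same meet with $1-z$. By Kaplansky's formula, each exceeds this meet by a projection of trace at most that of $z$. Hence
$$4\sum_g|S\,\triangle\, g^{-1}S|\,\|p^g\|_2^2=\|\theta(p)-F\theta(p)F\|_2^2<\infty .$$

If $g=g_1\cdots g_r$ is reduced, take $h=(g_{a+1}\cdots g_r)^{-1}$ for $1\le a\le r$. Then $gh$ ends in the factor of $g_a$, and $h$ does not. Summing over the finitely many factors gives $\sum_S|S\triangle g^{-1}S|\ge|g|$. So $\sum_g|g|\,\|p^g\|_2^2<\infty$, and (6) and Lemma 1 finish the proof. ∎

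## 4. A commutator estimate

Let $W,W'$ be finite-dimensional Hilbert spaces. The algebra $M$ acts on $\mathcal H\otimes W$ by left multiplication. Call a bounded operator $X:\mathcal H\otimes W\to\mathcal H\otimes W'$ *smooth* if, for some constant $C_X$,
$$\|[x,X]\|_{\mathcal S^3}\le C_X\|x\|_{\mathcal A}\qquad\text{for all }x\in\mathcal A .$$
Operators commuting with $M$ are smooth. So are sums, products and adjoints of smooth operators.

If $X$ is smooth with closed range, its polar part is smooth. Indeed, the polar part is $Xg(X^*X)$ with $g$ holomorphic near the spectrum of $X^*X$. One then applies $[x,(\zeta-B)^{-1}]=(\zeta-B)^{-1}[x,B](\zeta-B)^{-1}$, with $B=X^*X$, in the Cauchy integral.

The next lemma is a variant of Vergnioux's rapid decay inequality [V2].

**Lemma 2.** *Let $v:H_l\to H_m\otimes H_k$ and $v':H_{l'}\to H_m\otimes H_{k'}$ be as in (2), with $j$ and $j'$ cups. For $x\in H_m\boxtimes H_m$, define $L_x(y)=(v'\boxtimes v)^*(x\otimes y)$ on $H_{k'}\boxtimes H_k$. Then*
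$$\|L_x\|\le Cq^{(j+j')/2}\|x\|_2,\qquad \|L_x\|_{\mathcal S^2}^2=\frac{d_ld_{l'}}{d_m^2}\|x\|_2^2 .$$

*Proof.* The equality follows from (4).

For the inequality, let $j_0$ be the largest multiple of $s$ not exceeding $j$. On $H_m\otimes H_k$, the map $v^*$ is the contraction $1\otimes t_{j_0}^*\otimes1$ followed by a map of norm at most $C$. This follows from (2) and (3), after splitting off the outermost cup if $j_0=j-1$. Factor $v'^*$ in the same way, with $j_0'$.

By (4), $t_{j_0'}\boxtimes t_{j_0}$ is a maximally entangled unit vector in the tensor square of $H_{j_0'}\boxtimes H_{j_0}$. Contracting $x\otimes y$ against it therefore gives $(d_{j_0}d_{j_0'})^{-1/2}$ times a matrix product of $x$ and $y$, in suitable orthonormal bases. The Hilbert–Schmidt norm is submultiplicative. ∎

For $1\le c\le s$, let $P^{(c)}$ be the equivariant projection on
$$\mathcal H\otimes V_1=\bigoplus_k(H_k\otimes V)\boxtimes H_k$$
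that acts on the $k$-th summand as $(f_{k+c}\otimes1_{s-c})\boxtimes1$.

**Proposition 3.** *The projection $P^{(c)}$ is smooth, and so is its counterpart on $\mathcal H\otimes V_2$.*

*Proof.* The two statements are symmetric. With the notation of (1) and (2), we first claim that
$$\|(1_m\otimes f_{k+c})(v\otimes1_c)-(v\otimes1_c)f_{l+c}\|\le Cq^i.\tag{7}$$
Put $t=1_h\otimes t_j\otimes1_{i+c}$. The two operators in (7) are
$$\gamma(f_m\otimes f_{k+c})\,t\,(1_h\otimes f_{i+c})(f_l\otimes1_c)$$
and
$$\gamma\big(f_m\otimes(f_k\otimes1_c)(1_j\otimes f_{i+c})\big)\,t\,f_{l+c}.$$
By (3), each is within $Cq^i$ of $\gamma(f_m\otimes f_{k+c})\,t\,f_{l+c}$. This proves (7).

Let $x\in A$, and let $B_{hij}$ be the block of $[x_m,P^{(c)}]$ from $A_k\otimes V_1$ to $A_l\otimes V_1$. By (5) and (7),
$$B_{hij}(y)=\sqrt{d_md_k/d_l}\,(w\boxtimes v^*)(x_m\otimes y),$$
where $w:H_m\otimes H_k\otimes V\to H_l\otimes V$ is an intertwiner of norm at most $Cq^i$.

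Decompose $H_k\otimes V$ and $H_l\otimes V$ into at most four irreducibles each. Then $w$ becomes a sum of at most sixteen maps $\lambda v'^*$, with $|\lambda|\le Cq^i$ and $|k-k'|,|l-l'|\le2$. We have $d_md_k/d_l\asymp q^{-2j}$ and $d_kd_l/d_m\asymp q^{-2i}$. Lemma 2 therefore gives
$$\|B_{hij}\|\le Cq^i\|x_{h+j}\|_2,\qquad\|B_{hij}\|_{\mathcal S^2}\le C\|x_{h+j}\|_2 .$$

Fix $i$ and put $B_i=\sum_{h,j}B_{hij}$. Its blocks occupy distinct positions $(l,k)=(h+i,j+i)$. So both $\|B_i\|^2$ and $\|B_i\|^2_{\mathcal S^2}$ are at most the sum of the corresponding squared block norms. Since $\sum_{h,j}\|x_{h+j}\|_2^2=\|x\|^2_{\mathcal A}$, we obtain
$$\|B_i\|_{\mathcal S^3}\le\|B_i\|^{1/3}\|B_i\|_{\mathcal S^2}^{2/3}\le Cq^{i/3}\|x\|_{\mathcal A}.$$
Summing over $i$ proves the estimate for $x\in A$.

For $x\in\mathcal A$, the commutators of $P^{(c)}$ with the partial sums of $\sum_m x_m$ converge in $\mathcal S^3$. They also converge to $[x,P^{(c)}]$ on each vector of $A\otimes V_1$, so the estimate extends to $x$. ∎

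## 5. The leading-term operator

Put $P=P^{(1)}$ on $\mathcal H\otimes V_1$. Let $Q$ be the *complement* of the corresponding projection on $\mathcal H\otimes V_2$. We keep these letters after tensoring with an identity operator. Set
$$\mathcal K=\mathcal H\otimes V_1\otimes V_2,\qquad\mathcal K'=\mathcal H\otimes V_1\otimes V_1 .$$
These are the same left $M$-module, but different representations of $G\times G$. On both, $P$ acts on the first two factors.

**Proposition 4.** *There is a smooth equivariant partial isometry $J:\mathcal K\to\mathcal K'$ with*
$$J^*J=P,\qquad JJ^*=P-\Pi,$$
*where $\Pi$ is a projection of rank $\kappa$ with range in $A\otimes V_1\otimes V_1$.*

*Proof.* For $r\geq0$ with $r+s-1\in s\mathbb N$, let $K_r$ be the range of $f_r\otimes1_{s-1}$. Put $K_{-1}=0$. In case O, $K_r=H_r$. In case S, $r$ is odd and $K_r\cong H_{r-1}\oplus H_{r+1}$.

Tensoring $f_k\otimes1_1\cong f_{k+1}\oplus f_{k-1}$ with $1_{s-1}$ gives $H_k\otimes V\cong K_{k+1}\oplus K_{k-1}$. Hence
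$$\mathcal K=\bigoplus_k\bigoplus_{\epsilon,\epsilon'=\pm1}\mathcal K_k^{\epsilon\epsilon'},\qquad \mathcal K_k^{\epsilon\epsilon'}\cong K_{k+\epsilon}\boxtimes K_{k+\epsilon'} .$$
The projection $P$ selects $\epsilon=+$, and $Q$ selects $\epsilon'=-$.

**Step 1.** *There is an equivariant operator $E$ on $\mathcal K$, commuting with $M$, such that $Q(1-P)E$ maps $\mathcal K_k^{++}$ onto $\mathcal K_{k+2}^{--}$ as $\lambda_k$ times a unitary, where*
$$\lambda_k=\frac{\sqrt{d_kd_{k+2}}}{d_k+d_{k+2}} .$$

In case O, define $\mu:\mathcal K\to\mathcal H$ by $\mu(x\otimes e_a\otimes e_b)=N^{-1/2}xu_{ab}$. By (5), $\mu$ vanishes on $\mathcal K_k^{+-}$ and $\mathcal K_k^{-+}$. It maps $\mathcal K_k^{\pm\pm}$ onto $A_{k\pm1}$ as $\sqrt{d_k/(Nd_{k\pm1})}$ times a unitary. Take $E=\mu^*\mu$.

In case S, take the projection
$$E(x\otimes e_a\otimes e_b)=xu_{ab}\otimes e_a\otimes e_b.$$
It is equivariant because $e_a\mapsto e_a\otimes e_a$ is an intertwiner. It also commutes with the diagonal algebra $\mathbb C^N\otimes\mathbb C^N$ acting on $V_1\otimes V_2$.

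A Temperley–Lieb morphism $\psi$ commutes with the action of $\mathbb C^N$ on the last factor $V$ exactly when it has the form $g\otimes1_1$. Indeed, commutation means
$$\psi(1\otimes\cup^*\otimes1_1)=(1\otimes\cup^*\otimes1_1)(\psi\otimes1_2).$$
This holds for $g\otimes1_1$. Conversely, precomposing with $1\otimes\cup\otimes1_1$ puts $\delta\psi$ in that form. So the spaces $K_r\boxtimes K_{r'}$ are irreducible and pairwise inequivalent for the joint action of $G\times G$ and $\mathbb C^N\otimes\mathbb C^N$.

It follows that $E$ is $0$ or $1$ on each of $\mathcal K_k^{+-}$ and $\mathcal K_k^{-+}$. On $\mathcal K_k^{++}\oplus\mathcal K_{k+2}^{--}$ it is given by a scalar $2\times2$ projection $E_k$.

The map $x\otimes e_a\mapsto\sum_bxu_{ab}\otimes e_a\otimes e_b$ identifies $\mathcal H\otimes V_1$ equivariantly with the range of $E$. This representation contains no $H_{k\pm2}\boxtimes H_{k\mp2}$, so $E$ vanishes on $\mathcal K_k^{+-}$ and $\mathcal K_k^{-+}$. It contains $H_{k+2}\boxtimes H_k$ exactly once, so $E_k$ has rank one.

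Let $\alpha$ be the first diagonal entry of $E_k$. Since $\sum_bu_{ab}=1$, the partial trace of $E$ over $V_2$ is the identity. Computing the trace of the compression of $E$ to $\mathcal K_k^{++}\oplus\mathcal K_k^{+-}$ in two ways gives
$$\alpha(\dim K_{k+1})^2=d_k\dim K_{k+1}.$$
Thus $\alpha=d_k/(d_k+d_{k+2})$. The off-diagonal entry of $E_k$ has modulus $\sqrt{\alpha(1-\alpha)}=\lambda_k$, as required.

**Step 2.** The numbers $\lambda_k$ are bounded away from $0$, so
$$QP+Q(1-P)EP(1-Q)$$
has closed range. Its polar part $Z$ is equivariant, and smooth by Proposition 3. We have $Z^*Z=P$, and $Q-ZZ^*$ projects onto $\bigoplus_{k<2}\mathcal K_k^{--}$. This space is the line $\mathbb C\mu^*(1)$ in case O, and zero in case S.

**Step 3.** *There is a smooth equivariant partial isometry $Y:\mathcal H\otimes V_1\to\mathcal H\otimes V_2$ with $YY^*=Q$ and $Y^*Y\le P$. The difference $P-Y^*Y$ is zero in case O and has rank one in case S.*

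The map $R(x\otimes e_a)=\sum_bxu_{ab}\otimes e_b$ is an equivariant unitary $\mathcal H\otimes V_1\to\mathcal H\otimes V_2$ commuting with $M$. Each of these two representations contains $H_{k+s}\boxtimes H_k$ exactly once, and $R$ matches these copies. In case O they span the ranges of $P$ and $Q$, so we take $Y=RP$.

In case S,
$$\operatorname{ran}P\cong\bigoplus_{k\ge0}(H_{k+2}\oplus H_k)\boxtimes H_k,\qquad\operatorname{ran}Q\cong\bigoplus_{k\ge2}H_k\boxtimes(H_{k-2}\oplus H_k).$$
The operator $RP^{(2)}$ matches the summands with unequal indices. For the others, define $\iota_a:\mathcal H\to\mathcal H\otimes V_a$, $a=1,2$, by $\iota_ax=x\otimes N^{-1/2}\sum_be_b$.

Closing the last strand of $f_{k+1}$ gives $(d_{k+1}/d_k)f_k$. So on $A_k$, the maps $P\iota_1$ and $Q\iota_2$ multiply norms by $\sqrt{d_{k+1}/(\delta d_k)}$ and $\sqrt{d_{k-1}/(\delta d_k)}$ respectively. Both factors are bounded away from $0$ for $k\ge2$, and the second vanishes for $k=0$. Take $Y$ to be the polar part of $RP^{(2)}+Q\iota_2\iota_1^*P$. Then $P-Y^*Y$ projects onto $\mathbb C\iota_1(1)$.

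**Step 4.** The flip $\Sigma:\mathcal K\to\mathcal H\otimes V_2\otimes V_1$ commutes with $M$. It is equivariant because $V_1$ and $V_2$ involve different factors of $G\times G$. Put $J=(Y^*\otimes1)\Sigma Z$. Then $J^*J=P$. The defect $P-JJ^*$ comes from Step 2 in case O and has rank $1$. In case S it equals $(P-Y^*Y)\otimes1_{V_1}$ and has rank $N$. ∎

## 6. Invariant cyclic cocycles

The fusion rules are multiplicity free. So by (5), a trilinear form $\phi$ on $A$ is $G\times G$-invariant exactly when there are scalars $\gamma_{klm}$ with
$$\phi(a,b,c)=\gamma_{klm}\,\tau(abc)\qquad(a\in A_k,\ b\in A_l,\ c\in A_m).\tag{8}$$
In particular, invariance is preserved by cyclic permutation of the arguments. A *cyclic cocycle* is a cyclically symmetric trilinear form such that
$$\phi(ab,c,d)-\phi(a,bc,d)+\phi(a,b,cd)-\phi(da,b,c)=0.\tag{9}$$
The form $\tau(abc)$ is one. The next lemma is related to Bichon's computations of bialgebra cohomology [Bi].

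**Lemma 5.** *Every invariant cyclic cocycle satisfies $\phi(a,b,c)=\phi(1,1,1)\,\tau(abc)$.*

*Proof.* Subtracting a multiple of $\tau(abc)$, assume $\phi(1,1,1)=0$. Equation (9) at $(1,b,c,1)$ gives $\phi(b,c,1)=\phi(1,bc,1)$, which is $0$ by (8). So $\phi$ vanishes whenever an argument is $1$.

In case S we also have $\gamma_{222}=0$. For orthogonal idempotents $e,e'$, equation (9) at $(e,e,e',e')$ gives $\phi(e,e',e')+\phi(e,e,e')=0$. Hence $e\mapsto\phi(e,e,e)$ is additive on orthogonal idempotents. Since $u_{1b}-1/N\in A_2$,
$$0=\phi(1,1,1)=\gamma_{222}\sum_b\tau\big((u_{1b}-\tfrac1N)^3\big)=\gamma_{222}(1-\tfrac1N)(1-\tfrac2N).$$

By (8), $\phi(a,b,c)=\tau(a\,\sigma(b,c))$ for an equivariant map $\sigma:A\otimes A\to A$. We have shown that $\sigma(1,\cdot)=\sigma(\cdot,1)=0$ and $\tau\circ\sigma=0$. Moreover,
$$\sigma(b,c)=\gamma_{2s,s,s}\,(bc)_{2s}\qquad(b,c\in A_0+A_s).\tag{10}$$

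Equation (9) says that
$$(b,b')(c,c')=(bc,\ b'c+bc'+\sigma(b,c))$$
is an associative product on $A\oplus A$. Its unit is $(1,0)$.

Every defining relation of $A$ has the form $\sum_r b_rc_r=a$, where $a,b_r,c_r$ are affine expressions in the generators. By (10), $\sum_r\sigma(b_r,c_r)$ is a multiple of $a_{2s}=0$. So the elements $(u_{ab},0)$ satisfy the defining relations. We obtain a homomorphism $a\mapsto(a,\beta(a))$ with
$$\beta(1)=\beta(u_{ab})=0,\qquad\beta(bc)=\beta(b)c+b\beta(c)+\sigma(b,c).$$

By induction on word length, $\beta$ is equivariant. So it is a scalar $\beta_k$ on each $A_k$, and $\beta_0=0$. Apply $\tau$ to the last identity with $0\ne b\in A_k$ and $c=b^*$. This gives $0=2\beta_k\tau(bb^*)$. Thus $\beta=0$, and hence $\sigma=0$. ∎

## 7. The index equals the trace

We prove Theorem C(2). For $a,b\in M$ define operators on $\mathcal K'$ by
$$\rho_1(a)=PaP,\qquad\rho_0(a)=JaJ^*,\qquad\omega_i(a,b)=\rho_i(ab)-\rho_i(a)\rho_i(b).$$
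Put $D=\rho_1-\rho_0$ and $\omega=\omega_1+\omega_0$. Identifying $\mathcal K$ and $\mathcal K'$ as $M$-modules, we have
$$\rho_0=J\rho_1J^*,\qquad\omega_0=J\omega_1J^*.\tag{11}$$
Also
$$D(a)=Pa\Pi+P[a,J]J^*,\qquad\omega_1(a,b)=[P,a](1-P)[b,P].$$
The range of $\Pi$ is a finite-dimensional subspace of $A\otimes V_1\otimes V_1$, so $\|a\Pi\|_{\mathcal S^3}\le C\|a\|_2$. Smoothness of $P$ and $J$ now gives
$$\|D(a)\|_{\mathcal S^3}\le C\|a\|_{\mathcal A},\qquad\|\omega_i(a,b)\|_{\mathcal S^{3/2}}\le C\|a\|_{\mathcal A}\|b\|_{\mathcal A}.$$
Hence
$$\phi(a,b,c)=\mathrm{Tr}\big(D(a)D(b)D(c)+D(a)\omega(b,c)+D(b)\omega(c,a)+D(c)\omega(a,b)\big)$$
is a cyclically symmetric trilinear form on $\mathcal A$, bounded for $\|\cdot\|_{\mathcal A}$.

**Lemma 6.** *We have $\phi(a,b,c)=\kappa\,\tau(abc)$ for all $a,b,c\in\mathcal A$.*

*Proof.* We check the hypotheses of Lemma 5 on $A$.

*Invariance.* The maps $a\otimes\xi\mapsto\rho_i(a)\xi$ are equivariant. So are the maps sending $a\otimes b\otimes c\otimes\xi$ to $D(a)D(b)D(c)\xi$ and to $D(a)\omega(b,c)\xi$. Compress them to the finite-dimensional subrepresentations $A_k\otimes V_1\otimes V_1$, take the partial trace, and sum over $k$. The resulting trilinear forms are invariant, and so are their cyclic permutations.

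*The cocycle identity.* We use Quillen's calculus of cochains [Q]. Multiply operator-valued multilinear maps on $A$ by concatenating their arguments. For a map $f$ of degree $n$, set
$$df(a_1,\dots,a_{n+1})=\sum_{r=1}^n(-1)^{r-1}f(a_1,\dots,a_ra_{r+1},\dots,a_{n+1}).$$
Then $d$ is a graded derivation, $\omega_i=d\rho_i-\rho_i^2$, and $d\omega_i=\rho_i\omega_i-\omega_i\rho_i$.

For trace-class-valued $f$, let $\int f$ be the signed sum of $\mathrm{Tr}\,f$ over the cyclic permutations of its arguments. This operation kills graded commutators of maps with values in conjugate Schatten classes. We have $\phi=\int f$ for $f=\frac13D^3+D\omega$, and expansion shows that the left side of (9) is $\int df$.

Let $\nabla=d-[\frac12(\rho_0+\rho_1),\,\cdot\,]$, with the graded commutator, and put $\eta=\omega_1-\omega_0$. The identities above give
$$\nabla D=\eta,\qquad\nabla\omega=\tfrac12(D\eta-\eta D).$$
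Since $\int D^2\eta=\int\eta D^2=-\int D\eta D$, we obtain
$$\int df=\int\nabla f=\int\eta D^2+\int\eta\omega-\frac12\int(D^2\eta-D\eta D)=\int(\omega_1^2-\omega_0^2).$$
Every term here is trace class. The last expression vanishes by (11) and $J^*J=P$.

*Conclusion.* We have $D(1)=\Pi$ and $\omega(1,1)=0$, so $\phi(1,1,1)=\kappa$. Lemma 5 proves the formula on $A$. Both sides are separately continuous for $\|\cdot\|_{\mathcal A}$, because $|\tau(abc)|\le\|a\|_2\|b\|\|c\|$. The formula therefore extends to $\mathcal A$, one variable at a time. ∎

*Proof of Theorem C(2).* Let $p\in M_n(M)$ be a projection with entries in $\mathcal A$. Amplify all operators to $(\mathcal K')^n$, and put $x=\rho_1(p)$ and $y=\rho_0(p)=JxJ^*$. Then $x-y\in\mathcal S^3$, while $x-x^2$ and $y-y^2$ lie in $\mathcal S^{3/2}$. By Lemma 6,
$$\kappa\tau(p)=\sum_{a,b,c}\phi(p_{ab},p_{bc},p_{ca})=\Psi(x,y),$$
where
$$\Psi(x,y)=\mathrm{Tr}\big((x-y)^3+3(x-y)(x-x^2+y-y^2)\big).$$

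The three Schatten conditions persist when $x$ and $y$ are perturbed by elements of $\mathcal S^{3/2}$. The derivative of $\Psi$ in $x$, in a direction $z\in\mathcal S^{3/2}$, is
$$3\,\mathrm{Tr}\Big(z\big((x-y)^2+(x-x^2+y-y^2)+(x-y)-x(x-y)-(x-y)x\big)\Big),$$
which simplifies to $6\,\mathrm{Tr}(z(x-x^2))$. Since $\Psi$ is antisymmetric, its derivative in $y$ in the direction $z$ is $-6\,\mathrm{Tr}(z(y-y^2))$.

We have $0\le x\le P$. Let $e=1_{[1/2,1]}(x)$, so that $e\le P$. Since $|e-x|\le2(x-x^2)$, the operator $z=e-x$ lies in $\mathcal S^{3/2}$. Along the path $x_t=x+tz$, $y_t=Jx_tJ^*$, the two derivatives cancel, because $J^*J=P$. Therefore
$$\kappa\tau(p)=\Psi(e,JeJ^*)=\mathrm{Tr}\big((e-JeJ^*)^3\big).$$
If two projections differ by an element of $\mathcal S^3$, the trace of the cube of their difference is an integer, namely their relative index [ASS]. ∎

## 8. Proofs of Theorem A and Corollary B

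We need a permanence property. Versions of it are due to Belinschi–Bercovici–Liu [BBL] for free random variables and to Sánchez-Peralta [SP] for groups. We include a short proof.

**Lemma 7.** *Let $M=M_1*_BM_2$ be a tracial amalgamated free product. Let $A_i\subset M_i$ be \*-subalgebras containing $B$. Suppose that all kernel dimensions of matrices over $A_1$ and over $A_2$ lie in a subgroup $\Lambda\subset\mathbb R$. Then the same holds over the algebra generated by $A_1$ and $A_2$.*

*Proof.* Replacing $T_0+T_1T_2$ by $\begin{pmatrix}T_0&T_1\\T_2&-1\end{pmatrix}$ preserves the kernel dimension. Repeating this, we reduce to $T=T_1+T_2$ with $T_i$ over $A_i$. Then $\ker T\cong\ker(T_1,\,-1)\cap\ker(T_2,\,1)$. So it suffices to treat $p=p_1\wedge p_2$, where $p_i$ is the kernel projection of a matrix over $A_i$.

Let $\mathbb E$ be the conditional expectation onto $M_n(B)$, and let $w$ be the support of $\mathbb E(p)$. Then $p\le w$. Each $p_i\wedge w$ is again a kernel projection over $A_i$, so we may assume $p_i\le w$. Put $p'=w-(p_1\vee p_2)$.

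On $L^2(M)$ we have $1=e_B+D_1+D_2$. Here $e_B$ projects onto $L^2(B)$, and $D_i$ projects onto the closed span of the reduced words ending in $M_i\ominus B$. The projection $D_2$ commutes with the left action of $M_1$, so $p'D_2p=p'p_1D_2p=0$. Likewise $p'D_1p=0$.

Since $p'p=0$, we get $p'e_Bp=0$, and hence $\mathbb E(p')\mathbb E(p)=0$. Thus $\mathbb E(p')=\mathbb E(p')w=0$, so $p'=0$. Kaplansky's formula gives $\tau(p)=\tau(p_1)+\tau(p_2)-\tau(w)\in\Lambda$. ∎

*Proof of Theorem A.* Theorem C gives the result for $O_N^+$ with $N\ge3$ and for $S_N^+$ with $N\ge5$. The case $O_2^+$ follows from the skew field embedding of [KT].

By Banica [B2], the matrix $(zu_{ab})$, with $z$ the coordinate on the circle, defines a trace-preserving embedding of $\mathrm{Pol}(U_N^+)$ into $L^\infty(\mathbb T)*L^\infty(O_N^+)$. Matrices over $\mathbb C[z^{\pm1}]$ have constant rank almost everywhere. So Lemma 7 applies with $B=\mathbb C$ and $\Lambda=\mathbb Z$.

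By Fima–Troupel [FT], $L^\infty(\mathbb Z_t\wr_*S_N^+)$ with its Haar trace is obtained from $L^\infty(S_N^+)$ by $N$ successive amalgamated free products. The $a$-th adjoins $\mathbb C^t\otimes\mathbb C^N$, with the uniform trace, over the copy of $\mathbb C^N$ spanned by the $a$-th row of $u$. The Hopf algebra is generated by $\mathrm{Pol}(S_N^+)$ and these finite-dimensional algebras. Apply Lemma 7 $N$ times with $\Lambda=\frac1{tN}\mathbb Z$. ∎

*Proof of Corollary B.* The rational closure is the subring of $\mathcal U$ consisting of the entries of $T^{-1}$, for square matrices $T$ over $A$ that are invertible over $\mathcal U$. Let $x=bT^{-1}c\ne0$ be such an entry, with $b$ a scalar row and $c$ a scalar column.

Row and column operations over $\mathcal U$ turn $\hat T=\begin{pmatrix}T&c\\b&0\end{pmatrix}$ into $T\oplus(-x)$. So $\dim\ker\hat T=\dim\ker x<1$, and Theorem A forces this dimension to be $0$. Thus $\hat T$ is invertible over $\mathcal U$, and $-x^{-1}$ is an entry of its inverse. This proves the first statement.

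If $a=a^*\in A$ is not scalar and $\lambda\in\mathbb R$, then $\dim\ker(a-\lambda)$ is an integer less than $1$. So the distribution of $a$ has no atom at $\lambda$. ∎
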